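\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\C{\mathbb{C}}
\def\F{\mathbb{F}}\def\OO{\mathcal{O}}\def\QQ{\mathcal{Q}}\def\RR{\mathcal{R}}
\def\NN{\mathcal{N}}\def\ZZ{\mathcal{Z}}\def\MM{\mathcal{M}}\def\JJ{\mathcal{J}}
\def\hh{\mathfrak{H}}\def\La{\Lambda}\def\Lb{\overline{\Lambda}}
\def\Qb{\overline{\mathbb{Q}}}
\def\le{\leqslant}\def\ge{\geqslant}
\def\ord{\operatorname{ord}}\def\Gal{\operatorname{Gal}}
\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}
\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}
\def\be{\begin{equation}}\def\ee{\end{equation}}

\begin{document}

\title[Primes of trace zero]{Primes of trace zero for abelian surfaces\\ with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

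\begin{abstract}
We show that a newform of weight 2 on $\Gamma_0(N)$ with coefficient field
$\Q(\sqrt d)$ has a Hecke eigenvalue $a_p$ of trace zero for infinitely many
primes~$p$, provided that $d$ is not a prime whose square divides~$N$. The proof
rests on a parity relation between these primes and the real points of a
Hilbert modular surface.
\end{abstract}
\maketitle

\section{An analogue of Elkies's theorem in dimension two}\label{S1}

We prove an analogue, for abelian surfaces with real multiplication, of the
following theorem~\cite{E}.

\begin{theorem}[Elkies]\label{T1}
The trace of Frobenius of an elliptic curve over $\Q$ vanishes at infinitely
many primes.
\end{theorem}

Let $f$ be a newform of weight 2 on $\Gamma_0(N)$ whose Hecke eigenvalues $a_p$
generate a real quadratic field $F=\Q(\sqrt d)$ of discriminant $D$, with $d$
squarefree. The abelian surface $A/\Q$ attached to $f$ has trace of Frobenius
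$t_p=a_p+a_p'$ at $p\nmid N$, where $'$ is the conjugation of $F$.

\begin{theorem}\label{T2}
Suppose that $d$ is composite or that $d^2\nmid N$. Then $t_p=0$ for infinitely
many primes $p$.
\end{theorem}

\noindent For example, each of the genus two curves $X_0(23)$, $X_0(29)$ and
$X_0(31)$ has exactly $p+1$ points over $\F_p$ for infinitely many $p$.
By~\cite{KW}, every abelian surface over $\Q$ whose algebra of $\Q$-endomorphisms
is a real quadratic field is isogenous to one of the surfaces $A$.

The heuristic of Lang and Trotter~\cite{LT} predicts that an abelian surface has
infinitely many primes of trace zero; see \cite{CDSS,A} for questions of this
type in higher dimension. The closest earlier result is that of Shankar and
Tang~\cite{ST}, generalized in~\cite{SSTT}: the reduction of $A$ fails to be
absolutely simple at infinitely many primes. At such a prime the ratio of two
Frobenius eigenvalues is a root of unity. Their theorem does not say which one,
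and for $t_p=0$ it has to be $-1$. Elkies's method, which plays a sign at the
real place against quadratic reciprocity, has been carried over to other modular
and Shimura curves \cite{J,BG,LMPT,C1,C2}. We use it on a surface, and, as in
\cite{Ch,ST}, we let the Hecke orbit of $A$ meet a fixed divisor.

If $f$ has complex multiplication, then $a_p=0$ for half of the primes. If it has
an inner twist $a_p'=\chi(p)a_p$, then $\chi$ is a nontrivial quadratic character
and $t_p=0$ for half of the primes. We assume from now on that $f$ has neither,
and that it satisfies the hypothesis of Theorem~\ref{T2}. That theorem will come
from a more precise statement, in which primes of trace zero are counted
modulo~2 by a sum over divisors. Let $S$ be any finite set of primes containing
the primes below~17, the prime factors of $ND$, and an odd prime $\ell_0\nmid D$.
Given an odd integer $R>1$ prime to $D$, we put
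\[ \QQ=\{q\notin S \text{ prime} \mid q\equiv 1 \ (\mathrm{mod}\ R),\ q \text{ inert in } F\}\;. \]

\begin{theorem}\label{T3}
There exist such an integer $R$, a step function $\sigma:\R_{>0}\to\Z/2$, and for
every product $n$ of distinct primes of $\QQ$ elements $\lambda_p(n)\in\Z/2$,
zero for almost all primes $p$, such that
\be\label{1} \sum_p\lambda_p(n)\;=\sum_{\substack{n=ab\\ a,\,b>0}}\sigma(a/b)\;, \ee
and such that the following hold.
\begin{itemize}
\item[(a)] The set of jumps of $\sigma$ is finite and is not stable under $x\mapsto 1/x$.
\item[(b)] If $p\notin S$ and $\lambda_p(n)\ne0$, then $t_p=0$.
\item[(c)] The set $\QQ$ can be divided into finitely many classes so that
$\lambda_p(qq_1)=\lambda_p(qq_2)$ whenever $p\in S$, the primes $q_1$ and $q_2$ are in the
same class, and $q\in\QQ\smallsetminus\{q_1,q_2\}$.
\end{itemize}
\end{theorem}

To deduce Theorem~\ref{T2}, suppose that $S$ contains all primes with $t_p=0$, and
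let $k$ be the number of classes in~(c). By~(a) the function
$\theta(x)=\sigma(x)+\sigma(1/x)$ has a jump $x_0$. Choose $\delta>0$ so that it
has no other jump in $[x_0e^{-k\delta},x_0e^{k\delta}]$. As $Y\to\infty$, the prime
number theorem for progressions provides $2k+2$ distinct primes in~$\QQ$ with
\[ q_j\sim Ye^{j\delta},\qquad q_j^*\sim Ye^{(j+1/2)\delta}/x_0\qquad(0\le j\le k)\;. \]
Two primes $q_i$, $q_j$ with $i<j$ lie in the same class, so by (b) and (c) the left
side of~\eqref{1} is the same for $n=q_i^*q_i$ and for $n=q_i^*q_j$. When $Y$ is large,
so is $\sigma(n)+\sigma(1/n)$. Hence $\theta(q_i/q_i^*)=\theta(q_j/q_i^*)$. This is
absurd, because exactly one jump of $\theta$ lies between these two arguments.

\begin{remark*}
We do not settle the case where $d$ is prime and $d^2\mid N$. The hypothesis serves
only to make $A$ semistable at $d$ in Lemma~\ref{L1}, and the proof goes through
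without it unless $A$ has bad, potentially supersingular reduction at $d$.
\end{remark*}

The $\lambda_p(n)$ are sums of Hilbert symbols, and \eqref{1} is the reciprocity law.
Section~\ref{S2} supplies the quadratic extensions entering these symbols, and
Section~\ref{S3} the function whose values they are paired with. Theorem~\ref{T3}
is proved in Section~\ref{S4}.

\section{Isotropic vectors and decomposition groups}\label{S2}

After an isogeny we may assume that the ring of integers $\OO$ of $F$ acts on $A$.
By theorems of Ribet \cite{R1,R2}, we have $\End(A_{\Qb})=\OO$, and for almost all
primes $\ell$
\be\label{2} \Gal(\Q(A[\ell])/\Q)=\{g\in\GL_2(\OO/\ell)\mid \det g\in\F_\ell^\times\}\;. \ee
The N\'eron--Severi group $P$ of $A_{\Qb}$ is thus the invertible $\OO$-module of
symmetric $\OO$-linear maps $A\to A^\vee$. The Galois group acts trivially on it,
and its intersection form has determinant $-D$ (see \cite[Ch.~IX]{G}). By a
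\emph{marked surface} we mean an abelian surface $B$, over any base, with an action
of $\OO$ and a $P$-polarization in the sense of~\cite{DP}. This is an $\OO$-linear map
from $P$ to the symmetric elements of $\Hom_\OO(B,B^\vee)$ which takes
polarizations to polarizations and induces an isomorphism $B\otimes_\OO P\cong B^\vee$.

For a marked surface $B$ over a field $k$ of characteristic different from $\ell$, let
$\La_\ell(B)$ be the orthogonal complement of $P$ in $H^2(B_{\bar k},\Z_\ell(1))$.
It has rank 4 and carries the quadratic form $Q(v)=-\frac12\,v\cdot v$. Put
$\Lb_\ell(B)=\La_\ell(B)/\ell$; we omit $B$ when $B=A$. For $\ell\nmid 2D$ the
space $\Lb_\ell$ is nondegenerate, of determinant $D$ up to squares. A
\emph{special class} on $B$ is a nonzero element of the N\'eron--Severi group
of $B_{\bar k}$ orthogonal to $P$. Neither $A$ nor any marked surface isogenous to it has one.

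Let $E$ be an extension of $\Q_\ell$ containing $\sqrt d$, or let $E=\F_\ell$ with
$\ell$ odd and split in~$F$. The action of $\OO$ splits $T_\ell A\otimes E$ into
two planes $V_1$, $V_2$. Viewing $H^2$ as a space of alternating forms, we see that
$P$ spans the forms for which $V_1\perp V_2$. Hence $\det V_1=\det V_2$ is the
cyclotomic character $\omega$, and
\be\label{3} \La_\ell\otimes E\;\cong\; V_1\otimes V_2\otimes\omega^{-1}\;, \ee
the isotropic vectors being the pure tensors.

We fix $\Qb\subset\C$, with complex conjugation $c$, and decomposition, Weil and
inertia groups $G_p\supset W_p\supset I_p$. Call a prime $p$ \emph{exceptional} if
$p=d$ and $A$ has good supersingular reduction at $p$. For an odd squarefree $R$
prime to $D$, an \emph{$R$-vector} on $B$ is an element of
$\prod_{r\mid R}\Lb_r(B)$ all of whose components are nonzero and isotropic.

\begin{theorem}\label{T4}
There is an odd squarefree integer $R$ prime to $D$ such that:
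\begin{itemize}
\item[(i)] if $p\in S$ or $p\mid R$, and $p$ is not exceptional, then $ge\ne -e$ for
all $g\in G_p$ and all $R$-vectors $e$ on $A$;
\item[(ii)] $R$ has prime factors $r_3\equiv2\pmod 3$ and $r_4\equiv3\pmod4$ which are inert in $F$.
\end{itemize}
\end{theorem}

An element of $W_p$ acting as $-1$ would contradict (i), so we first rule this out.

\begin{lemma}\label{L1}
If $A$ has potentially good reduction at $p$, and some $w\in W_p$ acts as $-1$
on $\La_\ell$ for a prime $\ell\ne p$, then $p$ is exceptional.
\end{lemma}
\begin{proof}
We may assume that $\omega(w)=p^k$ with $k\ge0$. By~\eqref{3}, $w$ acts on $V_1$ and
$V_2$ by scalars with $s_1^2=s_2^2=p^k=-s_1s_2$. Now $w$ acts through an endomorphism
of the reduction of $A$ over a finite extension~\cite{SeT}, and it commutes with $\OO$.
So $\alpha w$ has rational trace for all $\alpha\in\OO$, which means that $2s_1$ and
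$2s_2$ are conjugate elements of $F$. As $s_2=-s_1$ and $s_1^2=p^k$, we find that $k$
is odd and $d=p$. Then $p^2\nmid N$, so $A$ is semistable at $p$ and has good
reduction. A power of its Frobenius is a scalar, so the reduction is supersingular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
For each $p\in S$ of potentially good reduction, choose a finite Galois extension
$K_p/\Q_p$ over which $A$ has good reduction, and a Frobenius element $\Phi_p$ over
$K_p$. Its characteristic polynomial on $\La_\ell$ lies in $\Z[1/p][x]$, is independent
of $\ell\ne p$, and has roots of absolute value~1. If these are not all roots of unity,
let $u_p$ be one which is not. By Kronecker's theorem $u_p$ is not a unit. Let $M_0$ be a
Galois number field containing $i$, all $u_p$, and $\sqrt p$ for all $p\in S$, and let
$M_\infty=M_0(\mu_{2^\infty})$.

The equation $x^{2^j}=u_p$ has no solution in $M_\infty$ when $j$ is large. Indeed, the
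abelian group $\Gal(M_\infty/M_0)$ contains an element $\tau$ acting on $\mu_{2^\infty}$
as the $k$-th power for some integer $k>1$. If $x$ is a solution and $\tau x=\zeta x$,
then the relations $g\tau x=\tau gx$ show that $x^{k-1}/\zeta\in M_0$, so that $2^j$
divides $(k-1)\ord_{\mathfrak p}u_p$ for all primes $\mathfrak p$ of $M_0$. We can therefore
choose a $2$-power root $x_p$ of $u_p$ with $x_p\notin M_\infty$ and $x_p^2\in M_\infty$,
and an element $\tau_p\in\Gal(\Qb/M_\infty)$ with $\tau_px_p=-x_p$. Let $M$ be a Galois
number field containing $M_0$ and all $x_p$.

Next choose a prime $r_0\notin S$ which splits completely in $\Q(A[\ell_0])$,
satisfies~\eqref{2}, is unramified in $M$, and exceeds $[M:\Q]$. Then
\be\label{4} \Q(A[r_0])\cap M(\mu_{2^\infty})=\Q\;. \ee
For the intersection has degree prime to $r_0$, so it is fixed by $\SL_2(\OO/r_0)$, a
group generated by elements of order $r_0$. It is thus a subfield of $\Q(\mu_{r_0})$
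unramified at $r_0$.

Let $\RR$ be the set of primes $r\equiv3\pmod4$ outside $S$ which split completely in
$\Q(A[r_0])$, and modulo which every $p\in S$ is a square. These primes split in~$F$.
By~\eqref{4} and Chebotarev's theorem we can ask that a Frobenius element be trivial
on $\Q(A[r_0])$ and prescribe it freely on $M(\mu_{2^k})$, for any $k$. Prescribing $c$
shows that $\RR$ is nonempty. Prescribing $c\tau_p$ gives primes $r\in\RR$ with
$2^k\mid r+1$ and $x_p^{r+1}\equiv-1$ modulo a prime above $r$. Consequently, whenever
$u_p$ is defined,
\be\label{5} \text{the 2-part of the order of $\Phi_p$ on $\Lb_r$ is unbounded for $r\in\RR$.} \ee

Let $p\in S$ be nonexceptional. We claim that no $g\in G_p$ can negate a nonzero
isotropic vector of $\Lb_r$ for every $r\in\RR$. If $g$ does, then so does its pro-2
component, and we may assume that $g$ generates a pro-2 group. Fix $r\in\RR$. The
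squares in $\F_r^\times$ form a group of odd order containing $p$, so $\omega(g)=1$
in $\F_r$. By~\eqref{3}, $g$ has eigenvalues $s_1,s_2\in\F_r$ on $V_1,V_2$ with
$s_1s_2=-1$. They have 2-power order, so they equal $\pm1$. Since $g$ is semisimple of
determinant~1 on $V_i$, it is the scalar $s_i$. Thus
\be\label{6} s_1\ne s_2,\qquad g=-1 \text{ on } \Lb_r\qquad (r\in\RR)\;. \ee
If $A$ does not have potentially good reduction at $p$, then its reduction is potentially
toric. The lattice of its $p$-adic uniformization has rank one over $\OO$, so $G_p$ acts on it
by a character with values $\pm1$. This character is a quotient of both $V_1$ and $V_2$,
contrary to~\eqref{6}.

If $A$ has potentially good reduction, then $g$ has finite order on $\La_r$. When $u_p$ is
not defined this holds because $\Phi_p$ is semisimple, hence of finite order.
Otherwise $g^{2[K_p:\Q_p]}$ acts on all $\La_r$ as $\Phi_p^t$ for a single $t\in\Z_2$, its degree
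over $K_p$. By \eqref{5} and \eqref{6} we have $t=0$, so $g$ lies in $I_p$, which has finite
image. A matrix of finite order over $\Z_r$ congruent to $-1$ modulo an odd prime $r$
equals $-1$. Since in both cases $g$ acts as an element of $W_p$, this contradicts
Lemma~\ref{L1}, and the claim is proved.

For each $r$, the elements of $G_p$ negating a nonzero isotropic vector of $\Lb_r$ form a
closed set. By compactness the claim remains true, for all nonexceptional $p\in S$, with
$\RR$ replaced by a finite subset $\RR_0$. By~\eqref{4} there are primes $r_3,r_4\notin S$ as
in~(ii) which split completely in $\Q(A[r_0])$. Let $R$ be the product of the primes in
$\RR_0\cup\{\ell_0,r_0,r_3,r_4\}$. We have just proved (i) for $p\in S$. The group $G_{r_0}$ acts
trivially on $\Lb_{\ell_0}$, and for the remaining $p\mid R$ the group $G_p$ acts trivially
on~$\Lb_{r_0}$.
\end{proof}

At an exceptional prime we will use the following substitute for (i). The facts about
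crystalline representations needed in its proof can be found in~\cite{F}.

\begin{lemma}\label{L2}
Let $p$ be exceptional, and let $U\subset\La_p\otimes\Q$ be the space of vectors with
finite $G_p$-orbit. Then some class $\mu\in\Q_p^\times/\Q_p^{\times2}$ contains no value of $Q$ on~$U$.
\end{lemma}
\begin{proof}
The Hodge--Tate weights of $\La_p$ are $-1,0,0,1$, so $\dim U\le2$, and it suffices to
show that $U$ is anisotropic. Being crystalline with finite image, $U$ is unramified.
Apply~\eqref{3} with $E=F\otimes\Q_p$, a ramified quadratic field; then $V_1$ is
$T_pA\otimes\Q$ with its natural $E$-structure. A nonzero isotropic vector of $U$ would give an
$E$-line in $V_1$ stable under $I_p$. This line is a two-dimensional crystalline representation over
the completion $\breve\Q_p$ of the maximal unramified extension. Both its slopes have
absolute value $1/2$ and they are equal, because $A$ is supersingular. The sum of its Hodge--Tate weights is
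therefore odd, so the Hodge filtration has a step of dimension one over $\breve\Q_p$. The field
$E$ acts on this step, which is impossible since $E$ does not embed in $\breve\Q_p$.
\end{proof}

\section{The signs of a Hilbert modular function}\label{S3}

Fix $R$ as in Theorem~\ref{T4}, and let $\Delta$ be the product of $R$ and the primes in $S$.
Marked surfaces with full level $R$ structure have a fine moduli scheme, quasi-projective
over $\Z[1/R]$ and smooth over $\Z[1/DR]$ \cite{Ra,DP}. Passing to a finite \'etale cover and
then to the quotient by a finite group, we obtain the coarse moduli scheme $X$ over
$\Z[1/\Delta]$ of pairs $(B,\pm e)$, where $B$ is a marked surface and $e$ is an $R$-vector
on $B$, given up to sign. It is normal and of finite type over $\Z$.

Choose an infinite set $\MM$ of positive multiples $m$ of $4R$, with $m/R$ prime to $R$, no two of
which differ by a rational square factor. If $d$ is exceptional, we also require that
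all $m$ lie in the class $\mu$ of Lemma~\ref{L2}. (Take one such integer and multiply it by
large primes congruent to 1 modulo $8d$.) For $m\in\MM$, let $Z_m\subset X_\Q$ be the reduced
locus where $B$ has a special class $v$ with
\be\label{7} Q(v)=m,\qquad v\equiv\pm e \pmod R\;. \ee
It is a finite union of Hirzebruch--Zagier curves \cite{HZ,G}, and it is defined over $\Q$.
Let $\ZZ_m$ be its closure in $X$.

The divisor class group of a normal scheme of finite type over $\Z$ is finitely generated
(see~\cite{K}). The subgroup generated by the $\ZZ_m$ therefore has a finite quotient modulo~2, and
there is a rational function $\Psi$ on $X$ with
\be\label{8} \operatorname{div}\Psi=\sum_{m\in\MM}k_m\ZZ_m\;, \ee
where the sum is finite and some $k_m$ is odd. Since $X$ is normal, $\Psi$ is a unit outside
the support of~\eqref{8}. We now determine its signs.

Let $H=H_1(A(\C),\Z)$. Complex conjugation $c$ acts $\OO$-linearly on $H$, and its eigenspaces
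in $H_\Q$ are $F$-lines $H^\pm=Fh^\pm$. Write $h_1^\pm,h_2^\pm$ for the components of $h^\pm$ in the two
summands of $H_\R$ given by the real places of $F$. For $z=(z_1,z_2)\in\hh^2$, let $A_z$ be the
torus $H_\R/H$ with the complex structure in which $h_j^-=z_jh_j^+$. After multiplying $h^-$ by an
element of $F$, we have $A(\C)=A_{iy^0}$ with $y^0\in\R_{>0}^2$, and then all $A_z$ are marked surfaces.

Identify $H^2(A_z,\Z(1))$ with the unimodular lattice of alternating forms on $H$, and let $\La$
be the orthogonal complement of $P$ in it. An element $v\in\La$ is determined by the four numbers
$v_{\pm\pm}=v(h_1^\pm,h_2^\pm)$, and it is of type $(1,1)$ on $A_z$ exactly when
$v(h_1^--z_1h_1^+,h_2^--z_2h_2^+)=0$, that is,
\be\label{9} v_{--}-v_{+-}z_1-v_{-+}z_2+v_{++}z_1z_2=0\;. \ee
The Galois action of $c$ is induced by the isometry $\gamma=-c^*$, which is trivial on $P$.
If $\gamma e=-e$ and $y\in\R_{>0}^2$, then $(A_{iy},\pm e)$ is a real point of $X$. So the meromorphic function
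\[ G(z)=\prod_{\pm e,\ \gamma e=-e}\Psi(A_z,\pm e)\;, \]
where $\pm e$ runs through pairs of $R$-vectors, is real for $z=iy$.

\begin{theorem}\label{T5}
There is a step function $\sigma$ satisfying condition \textup{(a)} of Theorem~\ref{T3} such that
$G(ixy^0)$ has sign $(-1)^{\sigma(x)}$ for every $x>0$ for which $A_{ixy^0}$ has no special class.
\end{theorem}
\begin{proof}
The map $z\mapsto(A_z,\pm e)$ is the quotient by a discrete subgroup of $\SL_2(F)$. Noncentral
elements of this group have isolated fixed points, so the map is unramified in codimension one. By~\eqref{8}, the
divisor of $G$ is thus the sum of the curves~\eqref{9}, with multiplicities $k_{Q(v)}$, over all
$\pm v\in\La$ with $Q(v)\in\MM$ and $\gamma v\equiv-v\pmod R$. (Each such $v$ reduces to an $R$-vector,
since every $r\mid R$ divides $Q(v)$ exactly once.)

None of these $v$ is fixed by $\gamma$. If $\gamma v\ne-v$, then the real and imaginary parts of~\eqref{9}
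at $z=iy$ are the two nontrivial equations $v_{--}=v_{++}y_1y_2$ and $v_{+-}y_1+v_{-+}y_2=0$. They have
at most one solution in $\R_{>0}^2$. These points form a closed discrete set, which does not separate the quadrant and so causes no
change of sign. There remain the $v$ in
\[ \La^-=\{v\in\La\mid\gamma v=-v\}=\{v\in\La\mid v_{+-}=v_{-+}=0\}\;. \]
Rationally this lattice is the sum of two isotropic lines, the alternating forms on $H^+$ and
on $H^-$. Hence $Q$ is a multiple of $v_{++}v_{--}$ on it, and the multiple is positive by the
Hodge index theorem. For $Q(v)>0$ the curve~\eqref{9} meets the quadrant in the hyperbola
$y_1y_2=\rho(v)$, where $\rho(v)=v_{--}/v_{++}$. By the choice of $\MM$, different pairs $\pm v$ give
different hyperbolas. It follows that the sign of $G(iy)$ is a step function of $y_1y_2$, whose jumps
form the finite set
\[ \JJ=\{\rho(v)\mid v\in\La^-,\ Q(v)\in\MM,\ k_{Q(v)}\text{ odd}\}\;. \]
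This defines $\sigma$, with jumps at the $x$ for which $\eta x^2\in\JJ$, where $\eta=y_1^0y_2^0$.

Since $\La^-$ is an eigenlattice of an involution of a unimodular lattice, its dual is
contained in $\frac12\La^-$. So $Q$ restricts to a split binary form of discriminant 1 or~4,
equivalent to one of
\[ st,\qquad 2st,\qquad s^2-t^2\;. \]
Each of these represents every multiple of 4, so $\JJ$ is nonempty. Each also has an automorphism
which exchanges the isotropic lines and fixes a vector $v_0$ with $Q(v_0)>0$. Hence $\JJ$ is stable
under $\rho\mapsto\rho(v_0)^2/\rho$. If the jumps of $\sigma$ were stable under $x\mapsto1/x$, we would get
$\eta^2=\min\JJ\cdot\max\JJ=\rho(v_0)^2$. Then $v_0$ would be a special class on $A$, and there is none.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S4}

Let $n$ be a product of distinct primes of $\QQ$. Let $\Omega_n$ be the finite Galois set of pairs
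$\xi=(C,\pm e)$, where $C\subset A[n]$ is a free $\OO/n$-submodule of rank one and $e$ is an $R$-vector
on $A$. If $\phi:A\to A/C$ is the projection, then $A/C$ has a unique marking for which $\phi^*$ is
multiplication by $n$ on $P$. Since $n\equiv1\pmod R$, the map $\phi^*$ identifies the $R$-vectors
of $A/C$ with those of $A$. Thus $\xi$ gives a point $(A/C,\pm e)$ of $X$. It lies on no $Z_m$, so $\Psi(\xi)$
is a nonzero element of the field of definition of $\xi$.

Let $p$ be a prime or $\infty$, with $G_\infty=\{1,c\}$. Let $K_\xi$ and $K_\xi'$ be the fields of
definition over $\Q_p$ of $(C,\pm e)$ and of $(C,e)$, so that $[K_\xi':K_\xi]\le2$. Put $[\xi]_p=0$ if
$\Psi(\xi)$ is a norm from $K_\xi'$ to $K_\xi$, and $[\xi]_p=1$ otherwise. We define
\[ \lambda_p(n)=\sum_{\xi\in G_p\backslash\Omega_n}[\xi]_p\;\in\Z/2\;. \]
The $G_p$-orbits inside a Galois orbit correspond to the places above $p$ of its field of definition.
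Hilbert's reciprocity law over these fields therefore shows that almost all $\lambda_p(n)$ vanish, and that the
sum over the primes equals $\lambda_\infty(n)$. It remains to examine four kinds of places. The first
gives~\eqref{1}, and the others give (b) and (c).

\medskip\noindent$\bullet$ \emph{The real place.}
Here $[\xi]_\infty=1$ exactly when $cC=C$, $\gamma e=-e$ and $\Psi(\xi)<0$. For $q\mid n$ the ring
$\OO/q$ is a field, and the only $c$-stable lines in $A[q]$ are the two eigenlines. The $c$-stable $C$ thus
correspond to the factorizations $n=ab$: they are the kernels on $H_\R/H$ of the maps
\[ g=\tfrac12(a+b)+\tfrac12(a-b)\,c\;\in\End(H)\;. \]
As $g$ multiplies $H^+$ by $a$ and $H^-$ by $b$, it is an isogeny from $A$ to $A_z$ with $z=i(a/b)y^0$,
and $g^*=n$ on $P$. Also $g\equiv1\pmod R$. Hence $(A/C,\pm e)\cong(A_z,\pm e)$, and by
Theorem~\ref{T5} the pairs with this $C$ contribute $\sigma(a/b)$. This proves \eqref{1} and~(a).

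\medskip\noindent$\bullet$ \emph{Nonexceptional primes $p\mid\Delta$.}
By Theorem~\ref{T4}(i) we have $K'_\xi=K_\xi$ for all $\xi$, so $\lambda_p(n)=0$.

\medskip\noindent$\bullet$ \emph{Primes $p\nmid\Delta$.}
Suppose that $[\xi]_p=1$; we must show that $t_p=0$. The extension $K_\xi'/K_\xi$ is unramified.
So a power of the Frobenius element $\pi$ at $p$ sends $e$ to $-e$, and $\Psi(\xi)$ is not a unit.
The surface $A/C$ has good reduction, also when $p\mid n$, so $\xi$ extends to an integral point of $X$. Its
reduction must lie on some $\ZZ_m$, and is therefore also the reduction of an integral point of $Z_m$.
By specialization, the reduction of $A/C$ has a special class satisfying~\eqref{7}. Pulling it back
by $\phi$, we obtain a special class $v$ on the reduction of $A$ with $v\equiv\pm e\pmod R$.

Write $a_p=\alpha_1+\bar\alpha_1$ and $a_p'=\alpha_2+\bar\alpha_2$, with $|\alpha_j|=\sqrt p$. By~\eqref{3} the
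eigenvalues of $\pi$ on $\La_\ell$ are $u_1^{\pm1}$ and $u_2^{\pm1}$, where $u_1=\alpha_1/\alpha_2$ and
$u_2=\alpha_1/\bar\alpha_2$. Since $v$ has a finite orbit, at least one $u_j$ is a root of unity.
If both are, then so are $\alpha_1/\sqrt p$ and $\alpha_2/\sqrt p$. In that case $p\mid t_p$ and
$|t_p|\le4\sqrt p<p$, whence $t_p=0$.

Suppose that only one of them, say $u$, is a root of unity. The characteristic polynomial of $\pi$ is
rational, so $s=u+u^{-1}$ is an integer with $|s|\le2$. Since $\pi$ has finite order on the span of the
orbit of $v$, we have
\[ \pi^2v-s\,\pi v+v=0\;. \]
If $s=2$, then $\pi v=v$, and no power of $\pi$ could negate $e$. If $|s|\le1$, then $x^2-sx+1$ is
irreducible modulo one of the primes $r=r_3,r_4$ of Theorem~\ref{T4}(ii), so $v$ and $\pi v$ are
independent in $\Lb_r$. Pairing the displayed relation with $\pi v$ gives
$2\,v\cdot\pi v=s\,v\cdot v\equiv0\pmod r$. Thus $v$ and $\pi v$ span a totally isotropic plane in $\Lb_r$.
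This is impossible, because the determinant $D$ is not a square modulo $r$. Hence $s=-2$, that is,
$\alpha_1=-\alpha_2$ or $\alpha_1=-\bar\alpha_2$, and again $t_p=0$. This proves~(b).

\medskip\noindent$\bullet$ \emph{The exceptional prime $p=d$, if there is one.}
Let $K/\Q_p$ be a finite unramified extension over which the Frobenius of $A$ is an integer
congruent to 1 modulo $R$. All pairs $(C,e)$, for all $n$, are defined over $K$. Hence $[\xi]_p$ is
$\ord_p\Psi(\xi)$ modulo~2 if $K_\xi'\ne K_\xi$, and is 0 otherwise.

Let $\NN$ be the moduli scheme over $\Z_p$ of marked surfaces $B$ with an $\OO$-linear isomorphism
$A[R]\cong B[R]$ respecting the Weil pairings attached to $P$. Each $R$-vector $e$ on $A$ defines a map
$\NN_K\to X_\Q$, and so a function $\Psi_e$ on $\NN_K$. The surfaces $A/C$, for all $n$ and $C$, are points of the
compact space $\NN(\OO_K)$. Let $\Sigma$ be the closure of this set of points.

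We claim that no $B\in\Sigma$ has, in characteristic zero, a special class $v$ with $Q(v)=m\in\MM$.
Such a class would be defined over a finite extension $K''/K$. For each $j$, the quadratic modules
$\La_p(\,\cdot\,)/p^j$ form a finite \'etale cover of $\NN_K$. By Krasner's lemma its fibre, with the Galois action, is
locally constant on $\NN(K)$. At the points $A/C$ the fibre is isometric to $\La_p/p^j$ by means of
$n^{-1}\phi^*$, so the same is true at $B$. Thus for every $j$ the module $\La_p/p^j$ contains a vector defined
over $K''$ with $Q\equiv m$. By compactness $\La_p$ contains a vector defined over $K''$ with $Q=m$.
This contradicts the choice of $\mu$ in Lemma~\ref{L2}.

The functions $\Psi_e$ are therefore continuous and nowhere zero on $\Sigma$. So there is an integer $j\ge1$
such that, on $\Sigma$, the valuations $\ord_p\Psi_e$ depend only on the image of the point in $\NN(\OO_K/p^j)$.

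For $q_1\in\QQ$, choose representatives $C_1$ of the $G_p$-orbits of $\OO/q_1$-lines in $A[q_1]$. Define the
\emph{type} of $C_1$ to be its field of definition $K_1\subset K$, together with the image of $B=A/C_1$ in
$\NN(\OO_{K_1}/p^j)$. There are only finitely many types. For $q\ne q_1$, the contribution of $C_1$ to $\lambda_p(qq_1)$ is a
sum over the orbits of $\Gal(K/K_1)$ on the pairs $(C_2,\pm e)$, with $C_2$ a line in $B[q]$. This contribution depends
only on $q$ and on the type. Indeed, an isomorphism between two surfaces $B$ over $\OO_{K_1}/p^j$
matches their \'etale subgroups $C_2$ compatibly with the Galois action, and corresponding quotients
$B/C_2$ are points of $\Sigma$ which agree modulo $p^j$. Now put $q_1$ and $q_2$ in the same class if, for every type,
the numbers of representatives of that type for $q_1$ and for $q_2$ have the same parity. There are finitely
many classes, and within each of them $\lambda_p(qq_1)=\lambda_p(qq_2)$. This proves~(c). \qed

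\begin{thebibliography}{99}

\bibitem{A} M. A. Amri, \emph{On the Lang--Trotter conjecture for a class of non-generic abelian surfaces}, arXiv:2211.10523.

\bibitem{BG} S. Baba and H. Granath, \emph{Primes of superspecial reduction for QM abelian surfaces}, Bull. London Math. Soc. \textbf{40} (2008), 311--318.

\bibitem{Ch} F. Charles, \emph{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. \textbf{167} (2018), 2039--2072.

\bibitem{C1} F. Chen, \emph{Infinitely many supersingular primes for some Mumford's abelian fourfolds}, arXiv:2511.06654.

\bibitem{C2} \emph{Infinitely many supersingular primes for abelian varieties parametrized by Shimura curves}, preprint, arXiv:2612.35850.

\bibitem{CDSS} A. C. Cojocaru, R. Davis, A. Silverberg and K. E. Stange, \emph{Arithmetic properties of the Frobenius traces defined by a rational abelian variety}, Int. Math. Res. Not. (2017), no.~12, 3557--3602.

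\bibitem{DP} P. Deligne and G. Pappas, \emph{Singularit\'es des espaces de modules de Hilbert, en les caract\'eristiques divisant le discriminant}, Compositio Math. \textbf{90} (1994), 59--79.

\bibitem{E} N. D. Elkies, \emph{The existence of infinitely many supersingular primes for every elliptic curve over $\Q$}, Invent. Math. \textbf{89} (1987), 561--567.

\bibitem{F} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques semi-stables}, Ast\'erisque \textbf{223} (1994), 113--184.

\bibitem{G} G. van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.

\bibitem{HZ} F. Hirzebruch and D. Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. \textbf{36} (1976), 57--113.

\bibitem{J} D. Jao, \emph{Supersingular primes for points on $X_0(p)/w_p$}, J. Number Theory \textbf{113} (2005), 208--225.

\bibitem{K} B. Kahn, \emph{Sur le groupe des classes d'un sch\'ema arithm\'etique}, Bull. Soc. Math. France \textbf{134} (2006), 395--415.

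\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. \textbf{178} (2009), 485--504.

\bibitem{LT} S. Lang and H. Trotter, \emph{Frobenius distributions in $\GL_2$-extensions}, Lecture Notes in Math. \textbf{504}, Springer, 1976.

\bibitem{LMPT} W. Li, E. Mantovan, R. Pries and Y. Tang, \emph{Infinitely many primes of basic reduction for some abelian fourfolds}, arXiv:2511.05322.

\bibitem{Ra} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. \textbf{36} (1978), 255--335.

\bibitem{R1} K. A. Ribet, \emph{Twists of modular forms and endomorphisms of abelian varieties}, Math. Ann. \textbf{253} (1980), 43--62.

\bibitem{R2} K. A. Ribet, \emph{On $l$-adic representations attached to modular forms II}, Glasgow Math. J. \textbf{27} (1985), 185--194.

\bibitem{SeT} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968), 492--517.

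\bibitem{SSTT} A. N. Shankar, A. Shankar, Y. Tang and S. Tayou, \emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi \textbf{10} (2022), e21.

\bibitem{ST} A. N. Shankar and Y. Tang, \emph{Exceptional splitting of reductions of abelian surfaces}, Duke Math. J. \textbf{169} (2020), 397--434.

\end{thebibliography}

\end{document}
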